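\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\defn}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title[Exponential mixing of dispersing billiards]{Exponential mixing of dispersing billiards\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every dispersing billiard with finite horizon and $C^3$ scatterers on a torus of any dimension, we code the Liouville measure by an irreducible countable Markov shift whose return time has exponential tails. As applications, the collision map and the billiard flow are ergodic and exponentially mixing, and the periodic Lorentz gas satisfies a nondegenerate central limit theorem. The scatterers need not be algebraic, and nothing is assumed about the complexity of the singularities.
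\end{abstract}

\maketitle

\section{Introduction}

Dispersing billiards are a basic mechanical model of chaos. In the plane, Sinai proved that they are ergodic \cite{Sinai}. When the horizon is finite, Young proved that the collision map mixes exponentially \cite{Y98}, and Baladi, Demers and Liverani proved the same for the flow \cite{BDL}.

In dimension at least three the singularities are a more serious obstacle. After the work of Sinai and Chernov on ergodicity \cite{SC}, B\'alint, Chernov, Sz\'asz and T\'oth found that the singularity sets are less regular than had been assumed, and recovered ergodicity for algebraic scatterers \cite{BCST02,BCST03}. For smooth scatterers, ergodicity \cite{BBT} and exponential mixing of the collision map \cite{BT08} were obtained under the hypothesis that the complexity of the singularities grows subexponentially. This hypothesis can fail \cite{BT12}; see \cite{Szasz} for a survey of the problem. We know of no unconditional result on exponential mixing in these dimensions, for the map or for the flow.

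We remove the hypothesis. Let $d\geq2$, and consider a locally finite family of pairwise disjoint compact convex bodies in $\R^d$, the {\em scatterers}, invariant under a lattice $\Lambda$. Assume that their boundaries are $C^3$ with positive definite second fundamental form, and that every line meets the interior of some scatterer. We call this a {\em dispersing billiard with finite horizon}. Let $\Omega\subset\R^d/\Lambda$ be the closure of the complement of the scatterers, and $n(q)$ the unit normal pointing into $\Omega$. The collision map $T$ acts on $M=\{(q,v):q\in\partial\Omega,\ |v|=1,\ \langle v,n(q)\rangle\geq0\}$ and preserves the probability $\mu$ proportional to $\langle v,n(q)\rangle\,dq\,dv$. The flow $\vf$ acts on $\Omega\times\mathbb S^{d-1}$ and preserves the normalized volume $\widehat\mu$.

\begin{main}
For every dispersing billiard with finite horizon there are a countable set $\mathcal B$, a Gibbs measure $m$ on the full shift $(\Sigma,\sigma)$ over $\mathcal B$, an injective map $\pi:\Sigma\to M$ and a function $R:\mathcal B\to\mathbb N$ such that:
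\begin{enumerate}[$(1)$]
\item $\mu$--a.e. orbit visits $\pi[\Sigma]$, and $\pi_*m$ is the normalized restriction of $\mu$ to $\pi[\Sigma]$.
\item The first return of $\pi(\omega)$ to $\pi[\Sigma]$ is $T^{R(\omega_0)}\pi(\omega)=\pi(\sigma\omega)$, and $\omega_0$ determines the scatterers that are hit until then.
\item $m[R>n]\leq Ce^{-cn}$ for some $C,c>0$.
\item The values of $R$ have greatest common divisor $1$.
\end{enumerate}
\end{main}

Gibbs measures are defined in Section \ref{ss-symbolic}. The following applications hold for every dispersing billiard with finite horizon.

\begin{theorem}\label{thm-map}
The map $T$ is ergodic, and for every $\alpha\in(0,1]$ there are $C,c>0$ such that for all $f,g\in C^\alpha(M)$ and $n\geq0$
$$
\left|\int f\cdot g\circ T^n\,d\mu-\int f\,d\mu\int g\,d\mu\right|\leq Ce^{-cn}\|f\|_{C^\alpha}\|g\|_{C^\alpha}.
$$
\end{theorem}

\begin{theorem}\label{thm-clt}
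Let $q_n\in\R^d$ be the $n$--th collision point of a lifted orbit with initial law $\mu$. Then $(q_n-q_0)/\sqrt n$ converges in law to a nondegenerate centered Gaussian vector.
\end{theorem}

\begin{theorem}\label{thm-flow}
For every $\alpha\in(0,1]$ there are $C,c>0$ such that for all $f,g\in C^\alpha(\Omega\times\mathbb S^{d-1})$ and $t\geq0$
$$
\left|\int f\cdot g\circ\vf^t\,d\widehat\mu-\int f\,d\widehat\mu\int g\,d\widehat\mu\right|\leq Ce^{-ct}\|f\|_{C^\alpha}\|g\|_{C^\alpha}.
$$
\end{theorem}

The plan of the proof comes from the work of Lima and Poletti on rank 1 geodesic flows \cite{LP}, which builds on \cite{BCS} and on the pressure gap of \cite{BCFT}. There, a pressure gap discards the singular set, and the geometric potential becomes H\"older on a countable Markov shift. Homoclinically related equilibrium states lift to one irreducible component, and so they coincide. We apply this plan to the ergodic components of $\mu$, with tangential orbits in the role of the singular set.

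Two new arguments are needed. The first proves the pressure gap for the geometric potential (Proposition \ref{prop-gap}). Itineraries do branch at tangencies, but one of the two branches has a very large Jacobian, so the branching does not contribute to the pressure. The second proves the homoclinic relation (Section \ref{ss-irreducible}). Ergodic components have finite perimeter, and hyperbolicity would expand their boundary.

Other ingredients are borrowed. The description of orbits as shortest paths, and the link with nonpositive curvature, are in \cite{BFK}; estimates close to Lemma \ref{lem-hyp} are in \cite{Stoyanov}. Monotone quadratic forms and characteristic lines of singularities are standard \cite{LW}. Deducing a Markov structure from small boundary pressure goes back to Buzzi and collaborators \cite{BMD,BS}, see also \cite{Climenhaga}. For the flow we use Dolgopyat's twisted transfer operators \cite{Dolgopyat} and Liverani's observation that the temporal distance of a contact flow is almost bilinear \cite{Liverani}.

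We do not treat infinite horizon or intersecting scatterers.

\section{Preliminaries}

Throughout, $C$ denotes a large constant, $c$ a small positive constant and $\beta$ a constant in $(0,1)$. They may change from line to line.

\subsection{Symbolic dynamics}\label{ss-symbolic}

Consider a directed graph with finitely many vertices and countably many edges. Its {\em Markov shift} is the left shift $\sigma$ on bi-infinite paths of edges. The {\em irreducible components} are the Markov shifts of the strongly connected components. A function $\psi$ is {\em locally H\"older} if it varies by at most $C\beta^n$ on paths that agree on $[-n,n]$, for all $n\geq0$. We write $\psi_n$ for its Birkhoff sums and $P(\psi)$ for its pressure.

\defn{Gibbs measure} An invariant probability $m$ is Gibbs for $\psi$ if $m[\omega_0\cdots\omega_{n-1}]\asymp e^{\psi_n(\omega)-nP(\psi)}$, uniformly in $\omega$ and $n$.

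\medskip
Let $\psi$ be locally H\"older with $\sum_e\sup_{[e]}e^\psi<\infty$. By Sinai's lemma it is cohomologous to a function of the future, and the following facts apply.
\begin{enumerate}[(G1)]
\item An irreducible shift has a unique Gibbs measure $m$, which is ergodic. Every invariant probability $\nu$ with $\psi\in L^1(\nu)$ and $h(\nu)+\int\psi\,d\nu\geq P(\psi)$ equals $m$ \cite{MU,BS}.
\item For a full shift, write $\omega=(\xi,\eta)$ with $\xi=(\omega_i)_{i<0}$ and $\eta=(\omega_i)_{i\geq0}$, and let $m^-,m^+$ be the marginals. Then $m$ has a locally H\"older density with respect to $m^-\times m^+$, bounded away from $0$ and $\infty$. The transfer operator $L$ of $m^+$ has weights with locally H\"older logarithm. For $\beta$ close to $1$ it has a spectral gap on bounded functions that are Lipschitz for the metric $\beta^{\min\{i:\eta_i\neq\eta_i'\}}$ \cite{MU,AD}.
\item For a full shift, let $R(\eta_0)\in\mathbb N$ have exponential tails and greatest common divisor $1$. On the one-sided tower of height $R$, correlations between a bounded Lipschitz function and a bounded function decay exponentially. Bounded Lipschitz functions of zero mean satisfy the central limit theorem, with zero variance only for coboundaries \cite{Y99}.
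\end{enumerate}

\subsection{Virtual orbits}

Let $\tau_{\min}$ be the least distance between scatterers. By compactness there are $\tau_{\max},\ve_0>0$ such that every segment of length $\tau_{\max}$ has a point at depth $\ve_0$ inside a scatterer.

\defn{Letters} A letter is an ordered pair of distinct scatterers at distance at most $\tau_{\max}$, up to translation by $\Lambda$. There are finitely many letters. A sequence of scatterers $(O_i)$ is described by its letters $a_i=(O_i,O_{i+1})$. We let $H_i$ be the hyperplane that bisects the shortest segment from $O_i$ to $O_{i+1}$.

\defn{Virtual orbit} It is a polygonal path with vertices $q_i\in O_i$ and unit directions $v_i$ (from $q_i$ to $q_{i+1}$) such that, for each $i$, either $v_i=v_{i-1}$, or $q_i\in\partial O_i$ and $v_i-v_{i-1}$ is a positive multiple of $n(q_i)$. We put $c_i=\frac12|v_i-v_{i-1}|$ and let $p_i$ be the point where the $i$--th segment crosses $H_i$. A virtual orbit with letters on a finite interval $[j,k]$ starts at $p_j$ and ends at $p_k$; these points are taken at bounded distance from the scatterers of their letters.

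\medskip
Thus a virtual orbit may pass through scatterers. If $c_i>0$ then it reflects at $q_i$, and $c_i$ is the cosine of the angle of reflection. Virtual orbits exist for any letters and endpoints: minimize the length over $q_i\in O_i$. For infinite sequences of letters, take limits.

\defn{Margin} Let $\gamma_i$ be the distance from $[q_i,q_{i+1}]$ to the scatterers other than $O_i,O_{i+1}$, truncated at $\tau_{\min}$. The margin at $i$ is $\rho_i=\min\{c_i,c_{i+1},\gamma_i\}$. A {\em regular orbit} is a bi-infinite virtual orbit with all margins positive. Equivalently, it is a billiard orbit without tangencies.

\medskip
The $i$--th segment crosses $H_i$ at an angle bounded below. We give its line the coordinates $(p_i,y_i)$, where $y_i$ is the component of $v_i$ parallel to $H_i$. Reflections are symplectic in these coordinates. The set $M^\circ=\{\rho_0>0\}$ becomes a bounded open subset of finitely many copies of $\R^{2d-2}$, and $\mu$ becomes a multiple of Lebesgue measure. The lines tangent to a scatterer form a compact $C^1$ hypersurface, and a segment with $\rho_0<\ve$ lies on a line $C\ve$--close to one of these hypersurfaces. Hence
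\begin{equation}\label{eq-margin-measure}
\mu[\rho_0<\ve]\leq C\ve .
\end{equation}

For two virtual orbits $x,x'$ with the same letters, let $\Delta$ denote the difference of corresponding quantities, and put
$$
d_i=|\Delta p_i|+|\Delta v_i|,\qquad Q_i=\langle\Delta p_i,\Delta v_i\rangle=\langle\Delta p_i,\Delta y_i\rangle .
$$
We have
\begin{equation}\label{eq-margin}
|\Delta c_i|\leq d_{i-1}+d_i,\qquad |\Delta\gamma_i|\leq Cd_i .
\end{equation}
The second bound holds because, by convexity, each segment is within $Cd_i$ of the union of the other segment with $O_i$ and $O_{i+1}$. Uniform convexity gives
\begin{equation}\label{eq-convex}
\langle q-q',n(q)\rangle\geq c|q-q'|^2\quad\text{for }q\in\partial O,\ q'\in O.
\end{equation}
Suppose that both orbits reflect at $O_i$. Write $\Delta q_i=sv_i+O(d_i)$, and apply \eqref{eq-convex} at $q_i$ if $s\leq0$ and at $q_i'$ if $s\geq0$. This gives
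\begin{equation}\label{eq-points}
|\Delta q_i|^2+\min\{c_i,c_i'\}|\Delta q_i|\leq Cd_i .
\end{equation}

\begin{lemma}\label{lem-hyp}
There are $m_0\geq1$ and $\theta\in(0,1)$ with the following property. Let $x,x'$ be virtual orbits with the same letters on $[j,k]$, where $k-j\geq2m_0$. Assume that the segments of $x$ with $j<i<k$ avoid the interiors of the scatterers. Then:
\begin{enumerate}[{\rm (1)}]
\item $d_i\leq C(\theta^{i-j}|\Delta p_j|+\theta^{k-i}|\Delta p_k|)$ for $j\leq i\leq k$.
\item If $j=-\infty$ then $d_k^2\leq CQ_k$, and if $k=\infty$ then $d_j^2\leq-CQ_j$.
\item If $Q_j\geq0$ then $d_k\geq c\,\theta^{-(k-j)}d_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow the quantity $\langle q-q',v-v'\rangle$ as $q,q'$ move along the two paths. Free flights of lengths $t,t'$ increase it by $\frac12(t+t')|v-v'|^2$. By \eqref{eq-convex}, the $i$--th vertex increases it by at least $c(c_i+c_i')|\Delta q_i|^2$. So, for any two virtual orbits with the same letters,
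\begin{equation}\label{eq-monotone}
Q_i-Q_{i-1}\geq c\left(|\Delta v_{i-1}|^2+|\Delta v_i|^2+c_i|\Delta q_i|^2\right).
\end{equation}

There are $m_0$ and $c_*>0$ such that among any $m_0$ consecutive vertices of $x$ one has $c_l\geq c_*$. Otherwise $x$ would stay within $\ve_0/2$ of a straight segment of length $\tau_{\max}$. At such a vertex, $d_{l-1}^2+d_l^2\leq C(Q_l-Q_{l-1})$. At any vertex, the components of $\Delta q_l$ orthogonal to $v_{l-1}$ and to $v_l$ differ by at most $Cc_l|\Delta q_l|$. Hence $d_{l-1}\leq Cd_l+C(Q_l-Q_{l-1})^{1/2}$, and the same holds with $d_{l-1},d_l$ exchanged. Therefore, whenever the indices lie in $[j,k]$,
\begin{equation}\label{eq-growth}
|Q_i|\leq d_i^2\leq C(Q_{i+m_0}-Q_i)\quad\text{and}\quad d_i^2\leq C(Q_i-Q_{i-m_0}).
\end{equation}
So positive values of $Q$ grow exponentially forward and negative values grow exponentially backward, at a rate that we call $\theta^{-2}$. Together with \eqref{eq-growth} and the boundedness of $Q$, this gives (2) and (3). It also gives
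$$
d_i^2\leq C\left(\theta^{2(i-j)}|\Delta p_j|d_j+\theta^{2(k-i)}|\Delta p_k|d_k\right).
$$
Taking $i=j$ and $i=k$ we get first $d_j+d_k\leq C(|\Delta p_j|+|\Delta p_k|)$, and then (1) for $i=j,k$. Substituting back gives (1) for all $i$.
\end{proof}

\subsection{Wave fronts}

We recall the standard formulas, see \cite{BCST03}. Along a virtual orbit with all $c_i>0$, a convex wave front has a curvature operator $B\geq0$ on $v^\perp$. A flight of length $t$ acts on tangent vectors to the front by $I+tB$, and replaces $B$ by $B(I+tB)^{-1}$. A reflection acts isometrically on tangent vectors, and adds $2c_iV^*KV$ to $B$. Here $K$ is the second fundamental form of $\partial O_i$, and $V$ is the projection along $v$ from $v^\perp$ to the tangent plane. One singular value of $V$ is $1/c_i$ and the others are $1$.

Let $B_i$ be the operator at $p_i$, extended by zero on $v_i$. After one reflection $0\leq B_i\leq2/\t_{\min}$, and we only consider fronts with this bound. Let $J_i$ be the expansion of the volume of the front from $p_{i-1}$ to $p_i$. The formulas give
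\begin{equation}\label{eq-J}
J_i\geq1,\qquad J_i\asymp1/c_i .
\end{equation}

\begin{lemma}\label{lem-dist}
After increasing $\theta<1$, there is $\kappa\geq1$ such that the following holds. Let $x,x'$ be as in Lemma \ref{lem-hyp}, with all $c_l,c_l'>0$, and put $e_l=(d_{l-1}+d_l)/\min\{c_l,c_l'\}^\kappa$. Then any fronts along $x$ and $x'$ satisfy
$$
\|\Delta B_i\|+|\Delta\log J_i|\leq C\theta^{i-j}+C\sum_{j<l\leq i}\theta^{i-l}e_l\qquad(j<i\leq k).
$$
\end{lemma}

\begin{proof}
First take two fronts along $x$, whose tangent vectors evolve from $p_l$ to $p_i$ by linear maps $A,A'$. These maps never contract, and they expand by a definite factor after each vertex whose cosine is at least $c_*$. Invariance of the symplectic form gives $A'^*(B_i-B_i')A=B_l-B_l'$. Hence $\|B_i-B_i'\|\leq C\theta^{i-l}\|B_l-B_l'\|$.

Next, $B_l$ and $\log J_l$ are uniformly Lipschitz functions of $B_{l-1}$. By the formulas, \eqref{eq-points} and the $C^3$ regularity, replacing $x$ by $x'$ in the $l$--th step changes them by at most $Ce_l$, for a suitable $\kappa$. Now replace the steps one at a time.
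\end{proof}

\defn{Unstable front} Along a regular orbit, fronts started at time $j\to-\infty$ converge to a front $B_i^u$, with expansions $J_i^u$. The vertices with cosine at least $c_*$ ensure that $B_i^u\geq c$ on $v_i^\perp$. The function $-\log J^u_1$ is the {\em geometric potential}.

\medskip
Fix letters on $[j,k]$ and consider the virtual orbits with all $c_i>0$. By \eqref{eq-monotone} they are determined by $(p_j,p_k)$. The Jacobian of $(p_j,y_j)\mapsto(p_j,p_k)$ is comparable to the expansion of the front emitted from the point $p_j$. Therefore
\begin{equation}\label{eq-volume}
dp_l\,dy_l\asymp\prod_{j<i\leq k}J_i^{-1}\,dp_j\,dp_k\qquad\text{for every }l\in[j,k].
\end{equation}
Along a regular orbit, Lemma \ref{lem-dist} allows us to use $J_i^u$ in this formula.

\section{Proof of Main Theorem}

Fix $\chi>0$ with $\theta e^{(\kappa+1)\chi}<1$.

\subsection{The pressure gap}

A {\em word} is a finite sequence of letters that occurs in a regular orbit. The {\em weight} of a word $w$ of length $n$ is
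$$
W(w)=\sup\prod_{0<i<n}J_i^u(x)^{-1},
$$
where the supremum is over the regular orbits $x$ with letters $w$ on $[0,n-1]$. Then $W(ww')\leq W(w)W(w')$, and $\mu[w]\leq CW(w)$ by \eqref{eq-volume}. Let $Z_n$ be the total weight of the words of length $n$.

\defn{Singular word} A word indexed by $[-n,n]$ is singular, of radius $n$, if some regular orbit with these letters has $\rho_0<e^{-\chi n}$.

\begin{proposition}\label{prop-gap}
We have $\lim\frac1n\log Z_n=0$, and the singular words of radius $n$ have total weight at most $Ce^{-cn}$.
\end{proposition}

\begin{proof}
The limit $P=\lim\frac1n\log Z_n$ exists by submultiplicativity, and $P\geq0$ because $\mu[w]\leq CW(w)$. Fix $\ve>0$, let $n$ be large and put $\delta=e^{-(\kappa+3)\ve n}$. For each word $w$ of length $n$ choose a regular orbit $x_w$ whose product is at least $W(w)/2$.

Call $w$ {\em grazing} if $c_i(x_w)<e^{-\ve n}$ for some $0<i<n$. Splitting $w$ at that vertex and using \eqref{eq-J}, we see that the grazing words have total weight at most
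\begin{equation}\label{eq-grazing}
Ce^{-\ve n}\sum_{0<i<n}Z_iZ_{n-i}\leq e^{(P-\ve/2)n}.
\end{equation}

If $w$ is not grazing, let $V_w$ be the set of virtual orbits with letters $w$ whose endpoints are within $\delta$ of the points $p_0,p_{n-1}$ of $x_w$. By Lemma \ref{lem-hyp} they stay $C\delta$--close to $x_w$, so they have $c_i\geq e^{-\ve n}/2$. By Lemma \ref{lem-dist} their expansion is comparable to that of $x_w$. Let $V_w^l$ be the set of their coordinates $(a_l,p_l,y_l)$ at time $l$. By \eqref{eq-volume},
\begin{equation}\label{eq-lower}
{\rm Leb}(V_w^l)\geq c\,\delta^{2d-2}W(w).
\end{equation}

\medskip\noindent
{\sc Claim:} If $V_w^l\cap V_{w'}^l\neq\emptyset$, then $w$ and $w'$ agree except possibly in their first and last letters.

\begin{proof}[Proof of the claim]
Let $x\in V_w$ and $x'\in V_{w'}$ have the same letter and line at time $i-1$, with $i<n-1$. They reflect at the same point, so they have the same line at time $i$. Suppose that their next scatterers differ, and that the scatterer $O$ of $x$ comes first on this line. The line enters $O$ with cosine at least $e^{-\ve n}/2$, so it reaches depth $ce^{-2\ve n}$ in $O$. This chord is part of the $i$--th segment of $x'$. Hence it is $C\delta$--close to $x_{w'}$, which avoids the interior of $O$. This is impossible for large $n$. The claim follows by induction, forward and backward from $l$.
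\end{proof}

So the sets $V_w^l$ have bounded overlap. By \eqref{eq-grazing} and \eqref{eq-lower}, $Z_n\leq e^{(P-\ve/2)n}+C\delta^{-2d}$. Hence $P\leq2d(\kappa+3)\ve$ for every $\ve$, that is, $P=0$.

Now let $w$ be singular and not grazing, of length $n=2l+1$. By Lemma \ref{lem-hyp}, every line in $V_w^l$ is $C\theta^l$--close to the line of a segment with margin less than $e^{-\chi l}$. So it is $Ce^{-\chi l}$--close to a tangent line, and the union of these sets $V_w^l$ has measure at most $Ce^{-\chi l}$. The singular words of radius $l$ therefore have total weight at most $e^{-\ve n/2}+C\delta^{-2d}e^{-\chi l}$. This is exponentially small if $\ve$ is small.
\end{proof}

\begin{lemma}\label{lem-cover}
Let $N$ be large. Consider the words of length $n$ in which at least $n/10$ positions are covered by singular subwords of radius at least $N$. Their total weight is at most $Ce^{-cn}$.
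\end{lemma}

\begin{proof}
By the Vitali lemma, such a word has disjoint singular subwords of lengths $n_1,\ldots,n_k>N$ with $\sum n_i\geq n/30$. By Proposition \ref{prop-gap} there is $c_1>0$ such that the singular words of length $s$ have total weight at most $Ce^{-2c_1s}$. Put $\ve=c_1/100$, so that $Z_s\leq Ce^{\ve s}$ for all $s$. The words whose subwords occupy prescribed positions then have total weight at most
$$
Ce^{\ve n-c_1n/30}\prod_{i=1}^kCe^{-c_1n_i}.
$$
The sum of the last product over all choices of positions is at most $(1+\sum_{s>N}Ce^{-c_1s})^n$, which is less than $e^{\ve n}$ if $N$ is large.
\end{proof}

\subsection{The coding}\label{ss-coding}

Fix $N$ as in Lemma \ref{lem-cover}, and so large that $\theta^Ne^{\chi N}$ is small compared with the constants of Section 2. From now on, new constants may depend on $N$.

For a bi-infinite sequence of letters $(a_i)$, let $n_i$ be the least $n\geq N$ such that $a_{i-n}\cdots a_{i+n}$ is a word and is not singular. We call $[i-n_i,i+n_i]$ the {\em window} of $i$. The letters in the window determine $n_i$.

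If all $n_i$ are finite, then the sequence belongs to a unique regular orbit. Indeed, by Lemma \ref{lem-hyp} and \eqref{eq-margin}, a virtual orbit with these letters has $\rho_i\geq e^{-\chi n_i}-C\theta^{n_i}>0$. The same comparison shows that every regular orbit has all $n_i$ finite. By definition it satisfies $\rho_i\geq e^{-\chi n_i}$.

\defn{Cut} An integer $j$ is a cut if $n_i\leq N+|i-j|$ for all $i\in\Z$. Its {\em type} is the word $a_{j-N}\cdots a_{j+N}$.

\medskip
If $j$ is a cut, then the windows of the indices $i\geq j$ lie in $[j-N,\infty)$, and those of the indices $i\leq j$ lie in $(-\infty,j+N]$. Moreover, the indices on one side of $j$ never prevent an integer on the other side from being a cut.

Define a graph whose vertices are the types. For each pair of consecutive cuts $j<k$ of a regular orbit, the word $e=a_{j-N}\cdots a_{k+N}$ is an edge from the type of $j$ to the type of $k$, of {\em duration} $R(e)=k-j$. By the preceding remarks, every bi-infinite path spells the letters of a regular orbit, whose cuts are exactly the junctions of the path. So the Markov shift of this graph is identified with the first return map of $T$ to
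$$
Y=\{\text{regular orbits with a cut at $0$ and infinitely many cuts on both sides}\}.
$$

If $l$ is not a cut, then some $i$ has $n_i-1\geq N+|i-l|$. The word of radius $n_i-1$ around $i$ is then singular and covers $l$. When $l$ lies between two cuts so does $i$, and this word lies inside the corresponding edge. Lemma \ref{lem-cover} gives
\begin{equation}\label{eq-tail}
\sum_{R(e)=n}W(e)\leq Ce^{-cn}.
\end{equation}
Suppose that an orbit has no cut in $[1,n]$. Then either a singular word of radius larger than $n$ meets $[1,n]$, or Lemma \ref{lem-cover} applies to its letters on $[1-2n,3n]$. Both events have exponentially small measure. Hence $\mu$--a.e. orbit visits $Y$.

Let $\psi=-\sum_{i=1}^R\log J_i^u$ be the induced geometric potential on $Y$.

\medskip\noindent
{\sc Claim:} $\psi$ is locally H\"older.

\begin{proof}[Proof of the claim]
Two paths that agree on $[-n,n]$ give orbits with common cuts $j\leq-n$ and $k\geq R+n$, and with the same letters on $[j-N,k+N]$. For $j\leq l\leq k$ put $s=\min\{l-j,k-l\}$. Then $d_l\leq C\theta^s$ and $c_l,c_l'\geq e^{-\chi(N+s)}$, so $e_l\leq C(\theta e^{\kappa\chi})^s$. Now sum the estimate of Lemma \ref{lem-dist} over $1\leq i\leq R$.
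\end{proof}

\begin{proposition}\label{prop-gibbs}
If an irreducible component has positive $\mu$--measure, then the normalized restriction $\nu$ of $\mu$ to it is the Gibbs measure of $\psi$, and $P(\psi)=0$.
\end{proposition}

\begin{proof}
Within $N$ steps of a cut, the $J_i^u$ are bounded. So on a cylinder of $n$ edges, $e^{\psi_n}$ is at most $C$ times the weight of the word that the edges spell. By \eqref{eq-tail}, $\sum_e\sup_{[e]}e^{\psi+\ve R}<\infty$ for small $\ve>0$.

Distinct finite paths spell distinct words, and $\sum_nZ_ne^{-\ve n}<\infty$. Hence $P(\psi-\ve R)\leq0$ for every $\ve>0$. The convex function $t\mapsto P(\psi+tR)$ is finite near $0$, so $P(\psi)\leq0$.

By Kac's formula and \eqref{eq-J}, both $R$ and $\psi$ are $\nu$--integrable. There are at most $C^n$ edges of duration $n$, so the partition into edges has finite entropy. By \eqref{eq-volume} and the claim, $\nu[\omega_0\cdots\omega_{n-1}]\leq Ce^{\psi_n(\omega)}$. Therefore $h(\nu)+\int\psi\,d\nu\geq0\geq P(\psi)$. We conclude by (G1) and the variational principle.
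\end{proof}

\subsection{Homoclinic relation and irreducibility}\label{ss-irreducible}

There are finitely many irreducible components, and by recurrence the path of a.e. orbit lies in one of them. The {\em period} of a component $\mathcal C$ is the greatest common divisor $k$ of the durations of its cycles. The vertices of $\mathcal C$ can be labeled by $\Z/k\Z$ so that each edge increases the label by its duration. For a.e. $x$ define
$$
\zeta(x)=(\text{component of }x,\ \text{label of the type of }j\text{ minus }j),
$$
where $j$ is any cut of $x$. The function $\zeta$ takes finitely many values, and $\zeta\circ T=\zeta+1$, where $1$ is added to the second entry. We will prove that $\zeta$ is a.e. constant.

\defn{Homoclinic relation} Two regular orbits $x,x'$ with the same letter at time $0$ are homoclinically related if some regular orbit has the letters of $x$ for $i\leq0$ and those of $x'$ for $i\geq0$, and the same holds with $x,x'$ exchanged.

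\medskip
In this case $\zeta(x)=\zeta(x')$, whenever both are defined. To see this, let $z$ be the first of the two orbits in the definition. It has the same $n_i$ as $x$ for all very negative $i$, and the same $n_i$ as $x'$ for all large $i$. So the remote past cuts of $x$ and the remote future cuts of $x'$ are cuts of $z$. Thus $z$ gives a path from the component of $x$ to that of $x'$, and the second orbit gives a path back. The two components coincide, and comparing labels along $z$ shows that the second entries agree.

\begin{lemma}\label{lem-bv}
Each level set $E$ of $\zeta$ has finite perimeter in $M^\circ$.
\end{lemma}

\begin{proof}
Let $G_\delta=\{x:\rho_i(x)\geq C_1\delta\theta^{|i|}\text{ for all }i\}$, where $C_1$ is a large constant. By \eqref{eq-margin-measure}, its complement has measure at most $C\delta$.

Let $x,x'\in G_\delta$ have the same letter at time $0$ and be $\delta$--close. Let $z$ be a virtual orbit with the past letters of $x$ and the future letters of $x'$. By Lemma \ref{lem-hyp}(2),
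$$
c\,d_0(z,x)^2\leq Q_0(z,x)-Q_0(z,x')\leq C\delta\,(d_0(z,x)+\delta).
$$
So $d_0(z,x)\leq C\delta$. By Lemma \ref{lem-hyp}(1), at time $i$ the orbit $z$ is $C\delta\theta^{|i|}$--close to $x$ if $i\leq0$, and to $x'$ if $i\geq0$. By \eqref{eq-margin} it is regular, provided $C_1$ is large. By symmetry $x$ and $x'$ are homoclinically related.

Let $\phi_\delta$ be a mollifier at scale $\delta$. Then
$$
\nabla(1_E*\phi_\delta)(x)=\int(1_E(x')-1_E(x))\nabla\phi_\delta(x-x')\,dx',
$$
and the integrand vanishes for a.e. pair $x,x'\in G_\delta$. So on any compact subset of $M^\circ$, for small $\delta$, this gradient has $L^1$ norm at most $C$, with $C$ independent of the compact set.
\end{proof}

On tangent vectors $w=(\dot p,\dot y)$ we use the form $Q(w)=\langle\dot p,\dot y\rangle$. If $\mathcal J$ is the normal Jacobi field of $w$, then $Q(w)=\langle\mathcal J,\mathcal J'\rangle$. This quantity is defined at every point of the orbit, and it does not decrease during flights or at reflections.

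\defn{Characteristic line} The characteristic line of a hyperplane is its symplectic orthogonal.

\medskip
Consider the hypersurface of lines tangent to a scatterer, at a line that touches it at $q$. Its tangent hyperplane is $\{\langle\mathcal J(q),n(q)\rangle=0\}$. So its characteristic line is spanned by $\mathcal J(t)=t\,n(q)$, with $t$ measured from $q$. Consequently:
\begin{equation}\label{eq-char}
\text{on this characteristic line, $Q<0$ before the tangency and $Q>0$ after it.}
\end{equation}

\begin{lemma}\label{lem-local}
The function $\zeta$ agrees a.e. with a locally constant function on $M^\circ$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset M^\circ$ be the union of the essential boundaries of the level sets, and let $\mathcal H$ be the Hausdorff measure of dimension $2d-3$. We use the theorems of De Giorgi and Federer \cite[Ch.~3]{AFP}: the essential boundary of a set of finite perimeter is rectifiable, and its $\mathcal H$--measure is the perimeter. So $\Gamma$ is rectifiable, $\mathcal H(\Gamma)<\infty$, and it suffices to show that $\mathcal H(\Gamma)=0$.

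At $\mathcal H$--a.e. $x\in\Gamma$, let $w(x)$ be a unit vector in the characteristic line of the approximate tangent hyperplane. Put $\Gamma^+=\{x\in\Gamma:Q(w(x))\geq0\}$. The points whose forward orbit has a tangency lie in countably many $C^1$ hypersurfaces, obtained by pulling back the first tangency. At $\mathcal H$--a.e. point of $\Gamma$ on such a hypersurface the two tangent hyperplanes agree, so $Q(w)<0$ by \eqref{eq-char}. Hence $\mathcal H$--a.e. point of $\Gamma^+$ has no tangency in the future.

Near such points $T^n$ is a diffeomorphism that permutes the level sets. So it maps these points injectively into $\Gamma$. Since it is symplectic, its Jacobian along $\Gamma$ is $|DT^nw|$, which is at least $c\theta^{-n}$ by Lemma \ref{lem-hyp}(3). The area formula gives $\mathcal H(\Gamma)\geq c\theta^{-n}\mathcal H(\Gamma^+)$ for all large $n$. Thus $\mathcal H(\Gamma^+)=0$. Reversing time, the set $\{Q(w)\leq0\}$ is also null.
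\end{proof}

\begin{proposition}\label{prop-one}
Exactly one irreducible component has positive measure, and its period is $1$.
\end{proposition}

\begin{proof}
By \eqref{eq-char}, the hypersurfaces defined by a past tangency and by a future tangency have different characteristic lines. So they are transverse.

Fix a scatterer $O$. The nontangential collisions with $O$ form a connected manifold. By Lemma \ref{lem-local} and $\zeta\circ T=\zeta+1$, the function $\zeta$ is a.e. constant near any such collision, unless both the incoming and the outgoing flights end in a tangency. The exceptional collisions form a closed subset of finitely many submanifolds of codimension two, which does not disconnect. So $\zeta$ has a single value $\zeta(O)$ on a.e. collision with $O$.

The same argument applies to the connected manifold ${\rm int}(\Omega)\times\mathbb S^{d-1}$. The component of the orbit of $(q,v)$ is locally constant if the forward or the backward ray first meets a scatterer transversally, and the remaining set has codimension at least two. Hence there is only one component.

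Finally, by transversality there is a line that is tangent to a scatterer $O'$, and that first meets scatterers $O$ and $O''$ transversally on the two sides of the tangency. Some nearby orbits go directly from $O$ to $O''$, and others visit $O'$ in between. So $\zeta(O'')=\zeta(O)+1=\zeta(O)+2$, and the period is $1$.
\end{proof}

To finish, fix a vertex $u$ of this component. Let $\mathcal B$ be the set of first return loops at $u$, with $R$ their duration. Let $\pi$ send a sequence of loops to the orbit that it spells, and put $Y_u=\pi[\Sigma]$. The potential induced by $\psi$ is locally H\"older. By Proposition \ref{prop-gibbs}, the normalized restriction of $\mu$ to $Y_u$ is its Gibbs measure $m$. Items (1), (2) and (4) follow from the construction and Proposition \ref{prop-one}.

By the Gibbs property, from any vertex and given any finite past, the path reaches $u$ within a bounded number of edges with probability bounded below. So the number of edges of a loop has exponential tails. By \eqref{eq-tail}, the duration of each edge has a uniformly bounded conditional exponential moment. These two facts give (3), and the Main Theorem is proved.\qed

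\section{Applications to the Lorentz gas}

\subsection{The collision map}

\begin{proof}[Proof of Theorem \ref{thm-map}]
By the Main Theorem, $(T,\mu)$ is isomorphic to the two-sided tower of height $R$ over $(\Sigma,m)$. In particular it is ergodic. Let $f,g$ have $C^\alpha$ norm $1$. By Lemma \ref{lem-hyp} and \eqref{eq-points}, they are within $C\theta^{\alpha k/2}$ of bounded functions $f_k,g_k$ of the letters $a_{-k},\ldots,a_k$. The functions $f_k\circ T^k$ and $g_k\circ T^k$ descend to the one-sided tower, where their Lipschitz constants are at most $Ce^{Ck}$. By (G3), the correlation of $f$ and $g$ is at most $C\theta^{\alpha k/2}+Ce^{Ck-cn}$. Take $k=\lfloor\ve n\rfloor$ with $\ve$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-clt}]
Write $O_i$ as the translate by $\lambda_i\in\Lambda$ of one of finitely many fixed representatives. Then $q_n-q_0=\lambda_n-\lambda_0+O(1)$. The vector $\lambda_1-\lambda_0$ is a function of $a_0$, and has zero mean by time reversal. Applying (G3) to its linear functionals gives the central limit theorem.

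Suppose that a nonzero functional $\ell$ has zero variance. Then $\ell(\lambda_R-\lambda_0)$ is a measurable coboundary over the one-sided full shift. It depends only on $\eta_0$, so it vanishes by \cite[Theorem 3.1]{AD}. Hence all the vectors $\lambda_R-\lambda_0$ lie in a proper sublattice $\Lambda'$ of finite index. In the billiard on $\R^d/\Lambda'$, orbits starting in one lift of $Y_u$ then never visit the other lifts. This contradicts Theorem \ref{thm-map} for that billiard.
\end{proof}

\subsection{The flow}

We first describe the roof function by generating functions. The points $p_0$ of the orbits in $Y_u$ lie in the interior of a ball $D\subset H_0$ of radius $C\theta^N$, with $C$ independent of $N$. Let $o$ be its center. For $\omega\in\Sigma$, write $(p(\omega),y(\omega))$ for the coordinates of $\pi(\omega)$.

Given a past $\xi$, take an orbit $x\in Y_u$ with this past. Let $S^n_\xi(p)$ be the length of the virtual orbit that has the letters of $x$ and joins $p_{-n}(x)$ to $p\in D$. At time $i$ this virtual orbit is $C\theta^{N+|i|}$--close to $x$. So its cosines and margins are at least $\frac12e^{-\chi(N+|i|)}$.

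The gradient of $S_\xi^n$ is the coordinate $y_0$ of this orbit. Its Hessian is the restriction to $H_0$ of the curvature of the front emitted from $p_{-n}(x)$. Apply Lemma \ref{lem-hyp} on $[-n,0]$, and then Lemma \ref{lem-dist} on $[-n/2,0]$. It follows that $S_\xi=\lim_n(S_\xi^n-S_\xi^n(o))$ exists in $C^2(D)$, does not depend on $x$, and satisfies $c\leq D^2S_\xi\leq C$. In the same way, if $\xi,\xi'$ have the same letters on $[-n,0]$ then
\begin{equation}\label{eq-S}
\|S_\xi-S_{\xi'}\|_{C^1}\leq C\beta^n,\qquad\|D^2S_\xi(p)-D^2S_{\xi'}(p')\|\leq C(\beta^n+|p-p'|).
\end{equation}
Define $S_\eta$ for a future $\eta$ in the same way. For $\omega=(\xi,\eta)$ we have $\nabla S_\xi=y(\omega)=-\nabla S_\eta$ at $p(\omega)$. Hence
$$
\Phi(\xi,\eta):=\min_D(S_\xi+S_\eta)
$$
is attained at $p(\omega)$, and it is locally H\"older by \eqref{eq-S}.

Let $t(\omega)$ be the flight time from $p(\omega)$ to $p(\sigma\omega)$. The time from $p_{i-1}$ to $p_i$ equals $\min_{q\in O_i}(|p_{i-1}-q|+|q-p_i|)$, which is Lipschitz in $(p_{i-1},p_i)$. So $t$ is locally H\"older. By additivity of length,
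$$
r(\eta):=t(\omega)+S_{\sigma\eta}(p(\sigma\omega))-S_\eta(p(\omega))
$$
depends only on $\eta$. It is locally H\"older, and $r\asymp R$ because $D$ is small. Likewise, $t(\omega)+S_\xi(p(\omega))-S_{\xi\eta_0}(p(\sigma\omega))$ depends only on the past $\xi\eta_0$. Subtracting and iterating, we obtain for every $w\in\mathcal B^n$
\begin{equation}\label{eq-cocycle}
r_n(w\eta)=\Phi(\xi w,\eta)-\Phi(\xi,w\eta)+(\text{a function of $\xi$ and $w$}).
\end{equation}
Let $\pi_r(\omega,s)$ be the point of the orbit $\pi(\omega)$ at time $s+S_\eta(p(\omega))$ after it crosses $D$. This map identifies the suspension flow with roof $r$ over $(\Sigma,m)$ with $(\vf,\widehat\mu)$.

\begin{proposition}\label{prop-osc}
There is $\delta>0$ such that for $|b|\geq1$ and all measurable $f,g$ bounded by $1$,
$$
\left|\int e^{ib\Phi(\xi,\eta)}f(\xi)g(\eta)\,dm\right|\leq C|b|^{-\delta}.
$$
\end{proposition}

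\begin{proof}
Assume that $b$ is positive and large. It suffices to prove the estimate for $m^-\times m^+$. Indeed, outside a set of exponentially small measure, $\Sigma$ is covered by $e^{Ck}$ cylinders on $[-k,k]$. On each of them the density in (G2) is constant up to $C\beta^k$, and we take $k$ to be a small multiple of $\log b$. Note that $\pi_*(m^-\times m^+)\leq C\,{\rm Leb}$.

Let $n=\lfloor\ve_1\log b\rfloor$. Call $x\in Y_u$ {\em good} if $\prod_{|i|\leq n}c_i\geq e^{-C_2n}$. By \eqref{eq-J} and \eqref{eq-volume}, the other points have measure at most $C^ne^{-C_2n}\leq e^{-n}$, if $C_2$ is large.

Around the $i$--th point of $x$, take a ball whose radius is a constant times a fixed power of $\min\{\rho_i,\rho_{i+1}\}$. On it the next letter is constant, and $T$ has Lipschitz constant at most a constant times a fixed power of $1/c_{i+1}$. The same holds for $T^{-1}$. Since $\rho_i\geq e^{-\chi(N+|i|)}$, we can fix $\ve_1$ so small that every point within $b^{-1/4}$ of a good point shares its letters on $[-n,n]$. Choose $\alpha\in(0,\frac14)$ with $\beta^n\leq Cb^{-\alpha}$, for $\beta$ as in \eqref{eq-S}, and put
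$$
h=b^{-1/2+\alpha/4},\qquad s=(bh)^{-1}=hb^{-\alpha/2}.
$$

Take a smooth partition of unity at scale $h$ in the coordinates $(p,y)$. It has $O(h^{-2d+2})$ members that meet $Y_u$. The members whose support contains no good point contribute $O(e^{-n})$ in total. Let $\phi$ be another member, and let $(\bar\xi,\bar\eta)$ be a good point in its support, with coordinates $(\bar p,\bar y)$. Let $U$ and $U'$ be the sets of pasts and of futures of the points of $Y_u$ in the support. For $\xi\in U$ and $\eta\in U'$, the vectors
$$
z(\xi)=\nabla S_\xi(\bar p)-\bar y,\qquad z'(\eta)=\nabla S_\eta(\bar p)+\bar y
$$
have size $O(h)$. Put $A^-=D^2S_{\bar\xi}(\bar p)$ and $A=A^-+D^2S_{\bar\eta}(\bar p)$. By \eqref{eq-S} and Taylor's formula, on $U\times U'$ we have
\begin{align*}
p-\bar p&=-A^{-1}(z+z')+O(hb^{-\alpha}),\qquad y-\bar y=z+A^-(p-\bar p)+O(hb^{-\alpha}),\\
\Phi&=S_\xi(\bar p)+S_\eta(\bar p)-\tfrac12\langle A^{-1}(z+z'),z+z'\rangle+O(h^2b^{-\alpha}).
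\end{align*}
So $U\times U'$ has measure $O(h^{2d-2})$. Up to an error $O(b^{-\alpha})$, the function $\phi$ is a smooth compactly supported function of $(z/h,z'/h)$. By Fourier inversion it is then an integral, of bounded total mass, of products of a character of $z$ and a character of $z'$. Since $bh^2b^{-\alpha}=b^{-\alpha/2}$, up to an error $O(h^{2d-2}b^{-\alpha/2})$ it remains to bound
$$
I=\int_U\int_{U'}e^{-ib\langle A^{-1}z,z'\rangle}f_1(\xi)g_1(\eta)\,dm^+dm^-,\qquad|f_1|,|g_1|\leq1.
$$

Let $a$ be the largest $m^-$--measure of a set of $\xi\in U$ whose vectors $z$ lie in a cube of side $s$, and define $a'$ likewise. By the first line of the expansion, the product of two such sets is sent by $\pi$ to a set of diameter $O(s)$. Hence $aa'\leq Cs^{2d-2}$.

Put $K=(h/s)^{d-1}$. The double large sieve inequality \cite[Lemma 2.4]{BI} states here that $|I|^2\leq CKEE'$. In it, $E$ is the measure of the pairs in $U\times U$ whose vectors $z$ are $Cs$--close, and $E'$ is the same quantity for $U'$. As $E\leq CKa^2$ and $E'\leq CKa'^2$, we get
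$$
|I|\leq CK^{3/2}s^{2d-2}=CK^{-1/2}h^{2d-2}\leq Cb^{-\alpha/4}h^{2d-2}.
$$
Summing over the partition of unity proves the proposition.
\end{proof}

Let $L_sf=L(e^{-sr}f)$, acting on the space $\Lip$ of (G2), with $\beta$ close to $1$. As $r$ has exponential tails, $L_s$ is holomorphic in a half-plane ${\rm Re}\,s>-2\ve_2$. For $|{\rm Re}\,s|\leq\ve_2$ it satisfies the usual inequalities
\begin{equation}\label{eq-LY}
\begin{aligned}
\|L_s^nf\|_\infty&\leq e^{Cn|{\rm Re}\,s|}\|f\|_\infty,\\
\Lip(L_s^nf)&\leq Ce^{Cn|{\rm Re}\,s|}\big((1+|s|)\|f\|_\infty+\beta^n\Lip(f)\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem-res}
There is $\ve>0$ such that $(1-L_s)^{-1}$ is holomorphic on $|{\rm Re}\,s|\leq\ve$, except for a simple pole at $0$ whose residue is a multiple of $f\mapsto\int f\,dm^+$. Its norm is at most $C|s|^C$ for $|{\rm Im}\,s|\geq1$.
\end{lemma}

\begin{proof}
Let $|b|$ be large, $n=\lceil C_3\log|b|\rceil$ with $C_3$ large, and $\|f\|_b=\max\{\|f\|_\infty,\Lip(f)/|b|\}$. Let $\|f\|_b\leq1$ and $|g|\leq1$. If $w$ denotes the last $n$ symbols of $\xi$, then
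$$
\int g\,L_{ib}^nf\,dm^+=\int e^{-ibr_n(w\eta)}f(w\eta)g(\eta)\,dm(\xi,\eta).
$$
By \eqref{eq-cocycle}, up to an error $O(|b|\beta^n)$ the integrand is $e^{-ib\Phi(\xi,\eta)}g(\eta)$ times a function of $\xi$ bounded by $1$. Proposition \ref{prop-osc} gives $\|L_{ib}^nf\|_{L^1}\leq C|b|^{-\delta}$. Since $|L_{ib}^{2n}f|\leq L^n|L_{ib}^nf|$, the spectral gap of $L$ gives $\|L_{ib}^{2n}f\|_\infty\leq C|b|^{-\delta}$. Then \eqref{eq-LY} gives
\begin{equation}\label{eq-dolgopyat}
\|L_{ib}^{3n}\|_b\leq C|b|^{-\delta}.
\end{equation}

The function $\log\|L_s^{3n}\|_b$ is subharmonic on the disc $|s-ib|\leq\ve_2$. It is at most $C\log|b|$ on the disc. By the same argument as for \eqref{eq-dolgopyat}, it is at most $C-\delta\log|b|$ on the vertical diameter. By the two constants theorem, there is $\ve>0$ independent of $b$ such that $\|L_s^{3n}\|_b\leq\frac12$ when $|s-ib|\leq\ve$. Summing the Neumann series proves the lemma for large $|{\rm Im}\,s|$.

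For any $b\neq0$, the operator $L_{ib}$ has spectral radius at most $1$ and essential spectral radius less than $1$ \cite{AD}. Suppose that $L_{ib}f=\lambda f$ with $|\lambda|=1$ and $f\neq0$. Then $|f|$ is constant and $e^{-ibr}f=\lambda f\circ\sigma$. So $L_{ikb}f^k=\lambda^kf^k$ for all $k$, which contradicts \eqref{eq-dolgopyat}. Hence $1-L_{ib}$ is invertible. Near $s=0$, the operator $L_s$ has a simple leading eigenvalue $1-s\int r\,dm^++O(s^2)$. The lemma follows by compactness, after decreasing $\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
By approximation we may assume that $f,g$ have Lipschitz norm $1$ and that $\int f\,d\widehat\mu=0$. Their correlation $\mathcal C(t)$ is Lipschitz in $t$, because $\|f\circ\vf^h-f\|_{L^1}\leq C|h|$.

Fix a past $\xi_*$ and $t_0>0$. On the one-sided suspension define $F(\eta,u)=f(\vf^{t_0}\pi_r((\xi_*,\eta),u))$, and define $G$ from $g$ in the same way. By the definition of $S_\eta$, the orbits of $\pi_r((\xi,\eta),0)$ and $\pi_r((\xi_*,\eta),0)$ cross $H_i$ at times and points that differ by $O(\theta^i)$. By \eqref{eq-points}, their $i$--th collision times differ by $O(\theta^{i/2})$. Hence $F$ and $G$ are within $Ce^{-ct_0}$ of $f\circ\vf^{t_0}$ and $g\circ\vf^{t_0}$ in $L^1$. Subtract from $F$ its mean. The correlation $\mathcal C_0$ of $F$ and $G$ then satisfies $|\mathcal C-\mathcal C_0|\leq Ce^{-ct_0}$.

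The same comparison, now for orbits with a common past, shows that if $\eta,\eta'$ share $n\geq1$ symbols then
$$
\int_0^{\min\{r(\eta),r(\eta')\}}|F(\eta,u)-F(\eta',u)|\,du\leq Ce^{Ct_0}R(\eta_0)\beta^n.
$$
Put $F_s(\eta)=\int_0^{r(\eta)}e^{su}F(\eta,u)\,du$ and $G_s(\eta)=\int_0^{r(\eta)}e^{-su}G(\eta,u)\,du$. By the exponential tails, $\|L_sF_s\|_{\Lip}\leq C(1+|s|)e^{Ct_0}$ and $\|G_s\|_{L^1}\leq C$ for $|{\rm Re}\,s|\leq\ve$.

The orbits that do not reach the roof before time $t$ contribute $O(e^{-ct})$ to $\mathcal C_0(t)$. The remaining part $\mathcal C_1(t)$ has Laplace transform
$$
\frac1{\int r\,dm^+}\int G_s\cdot(1-L_s)^{-1}L_sF_s\,dm^+ .
$$
Since $F$ has zero mean, the residue at $0$ vanishes. By Lemma \ref{lem-res}, the transform is holomorphic and bounded by $Ce^{Ct_0}(1+|s|)^C$ on $|{\rm Re}\,s|\leq\ve$. Convolve $\mathcal C_1$ with a mollifier at scale $h$, and move the inversion contour to ${\rm Re}\,s=-\ve$. This gives
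$$
|\mathcal C(t)|\leq C\left(h+e^{-ct_0}+e^{-ct}+h^{-C}e^{Ct_0-\ve t}\right).
$$
Take $h=e^{-t_0}$ and $t_0$ a small multiple of $t$.
\end{proof}

\end{document}
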